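# Matrix multiplication needs $3n^2-4n^{3/2}$ multiplications over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over every field, the rank of $n\times n$ matrix multiplication is at least
$$n^2+(2n-1)(\sqrt n-1)^2>3n^2-4n^{3/2}.$$
The previous bounds over $\mathbb C$, due to Landsberg and to Massarenti and Raviolo, give $3n^2-\Theta(n^2/\log n)$. Our bound also holds for multiplicative complexity, where commutativity of the entries may be used. There the previous bound over general fields was Bläser's $\frac52n^2-3n$. The proof identifies the determinant of a Koszul flattening with the Chow form of a Segre variety, and then cuts that variety greedily by coordinate hyperplanes.

## 1. Introduction

Let $F$ be a field. Write $\langle l,w,m\rangle$ for the multiplication of an $l\times w$ matrix $G$ by a $w\times m$ matrix $H$. Its *multiplicative complexity* $L_F(\langle l,w,m\rangle)$ is the least $r$ for which there is a polynomial identity
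$$GH=\sum_{i=1}^r f_i(G,H)\,g_i(G,H)\,C_i ,\tag{1}$$
where the $f_i,g_i$ are linear forms and the $C_i$ are $l\times m$ matrices over $F$. The *rank* $R_F(\langle l,w,m\rangle)$ is the least such $r$ when $f_i$ may depend only on $G$ and $g_i$ only on $H$. Thus $L_F\le R_F$.

The rank is symmetric in $l,w,m$. Over an infinite field, $L_F$ is the least number of nonscalar multiplications and divisions in any straight-line program for the product [BCS, Ch. 14].

### Previous results

Bläser proved the bound $\frac52n^2-3n$ over every field, first for the rank [B1] and then for the multiplicative complexity [B2] of $\langle n,n,n\rangle$. Over $\mathbb F_2$, Shpilka [S] proved $3n^2-O(n^{5/3})$ for both quantities. Over larger finite fields he obtained rank bounds with leading constants strictly between $\frac52$ and $3$.

Over $\mathbb C$, Landsberg [L] proved that for $p\le n-1$,
$$R_{\mathbb C}(\langle n,n,w\rangle)\ \ge\ n^2+\Big(2-\frac1{p+1}\Big)nw-c_p\,n,\tag{2}$$
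with $c_p=1+2p\binom{2p}{p-1}$. Massarenti and Raviolo [MR2] lowered the constant to $c_p=2\binom{2p}{p+1}-\binom{2p-2}{p-1}+2$. For $w=n$ they also obtained $\frac83n^2-7n$ and $\frac{11}4n^2-17n$. Since $c_p$ grows exponentially, the best choice of $p$ in (2) gives $3n^2-\Theta(n^2/\log n)$ for square matrices. To my knowledge these are the best bounds proved so far for large $n$.

Two stronger statements appear in the literature, but **they were not proved**. A preprint of [L] claimed $3n^2-4n^{3/2}-n$, and [MR1] claimed $3n^2-2\sqrt2\,n^{3/2}-3n$. Both rested on the same miscalculation of the error term, as Landsberg explains in the introduction of [L]. The authors replaced them by (2); see [L], [MR2] and the corrigendum to [MR1].

### The new result

**Theorem 1.** *For every field $F$ and all positive integers $l,m,w$,*
$$R_F(\langle l,w,m\rangle)\ \ge\ lm+(l+m-1)(\sqrt w-1)^2 .$$
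*If $l=m$, the same bound holds for $L_F(\langle l,w,m\rangle)$. In particular,*
$$R_F(\langle n,n,n\rangle)\ \ge\ L_F(\langle n,n,n\rangle)\ \ge\ 3n^2-4n^{3/2}+n+2\sqrt n-1 .$$

This improves the known bounds as follows.

* Over $\mathbb C$, the error term for the rank drops from order $n^2/\log n$ to order $n^{3/2}$. In the format of (2), the theorem gives $R_F(\langle n,n,w\rangle)\ge n^2+2nw-w-4n\sqrt w$.
* For multiplicative complexity over a general field, the leading constant rises from $\frac52$ to $3$.
* Over $\mathbb F_2$, the exponent in Shpilka's error term drops from $\frac53$ to $\frac32$.

The theorem implies the bound claimed in the preprint of [L]. It does not reach the constant $2\sqrt2$ of the withdrawn claim in [MR1]. It also leaves the leading constant for the rank at $3$. Finding any explicit complex $N\times N\times N$ tensors of rank above $3N$ is an open problem [Lo, §1.2].

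### Method

We use the framework of Bläser and Landsberg. A computation (1) determines a basis of the space of $l\times m$ matrices. Restricting to the span of $t$ vectors of the dual basis removes $lm-t$ products. The remaining products are counted with a Koszul flattening of Landsberg and Ottaviani [LO].

Earlier work keeps the Koszul matrix nonsingular, and bounds $t$ through the degree of its determinant. That degree is exponential in the number of slices used, so only $O(\log n)$ slices are affordable.

We use $l+m-1$ slices and allow the matrix to be slightly singular. Its determinant is the Chow form of $\mathbb P^{l-1}\times\mathbb P^{m-1}$, so its corank can be bounded by intersection theory. The main new ingredient is Theorem 4. It says that in *any* basis, some $t$ basis vectors support a fraction $t/(t+l+m-1)$ of the full Koszul rank.

## 2. Chow forms and bidegrees

In Sections 2–4, $K$ is an algebraically closed field of any characteristic. Put $U=K^l$ and $V=K^m$. Let $A=(U\otimes V)^*$ be the space of bilinear forms on $U\times V$. Set
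$$k=l+m-1,\qquad D=\binom{l+m-2}{l-1}.$$
The Segre variety $\Sigma=\mathbb P(U)\times\mathbb P(V)\subseteq\mathbb P(U\otimes V)$ has dimension $k-1$ and degree $D$. The elements of $A$ are the linear forms on the ambient space.

A *subvariety* is always nonempty, closed and irreducible. For a subvariety $Z\subseteq\Sigma$ put $d(Z)=\dim Z+1$. If $d(Z)\ge2$ and $E\in A$ does not vanish identically on $Z$, write
$$Z\cdot E=\sum_Y e_Y\,Y$$
for the intersection cycle. The $e_Y$ are positive integers, $d(Y)=d(Z)-1$, and $\sum e_Y\deg Y=\deg Z$.

**Chow forms.** We use two classical facts. See [GKZ, Ch. 3], and [DKS, §1] for a treatment over arbitrary fields. Let $d=d(Z)$.

* **(C1)** There is an irreducible polynomial $\mathrm{Ch}_Z$ on $A^d$, unique up to a scalar, that vanishes at $(X_1,\dots,X_d)$ exactly when the $X_s$ have a common zero on $Z$. It is homogeneous of degree $\deg Z$ in each $X_s$. For a point $Z=[z]$ it is $X_1(z)$.
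* **(C2)** If $Z\cdot E=\sum e_YY$ as above, then for some $c\in K^\times$,
$$\mathrm{Ch}_Z(E,X_2,\dots,X_d)=c\prod_Y\mathrm{Ch}_Y(X_2,\dots,X_d)^{e_Y}.$$

**Bidegrees.** Let $h_1,h_2$ be the hyperplane classes of the two factors of $\Sigma$. For positive integers $a,b$ with $a+b=d(Z)+1$, put
$$\deg_{a,b}Z=\int_Z h_1^{a-1}h_2^{b-1}.$$
We need only basic properties of intersection numbers [F, Ch. 2]. The number $\deg_{a,b}Z$ is a nonnegative integer. If it is positive, then any $a-1$ linear forms on $U$ and any $b-1$ linear forms on $V$ have a common zero on $Z$. The only nonzero bidegree of $\Sigma$ is $\deg_{l,m}\Sigma=1$.

The hyperplane class of the Segre embedding is $h_1+h_2$. Hence, with $d=d(Z)$,
$$\deg Z=\sum_{a+b=d+1}\binom{d-1}{a-1}\deg_{a,b}Z,\tag{3}$$
and, when $Z\cdot E=\sum e_YY$,
$$\sum_Ye_Y\deg_{a,b}Y=\deg_{a+1,b}Z+\deg_{a,b+1}Z\qquad(a+b=d).\tag{4}$$
Here and below $a,b\ge1$.

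**Lemma 2.** *Suppose $\deg_{a,b}Z>0$. Then every basis of $A$ contains at least $ab$ forms that do not vanish identically on $Z$.*

*Proof.* We have $\dim Z=a+b-2$. A general linear form on $U$, or on $V$, vanishes identically on no component of a given closed subset of $\Sigma$. So for general $\alpha_1,\dots,\alpha_a\in U^*$ and $\beta_1,\dots,\beta_b\in V^*$, no $a+b-1$ of these $a+b$ forms have a common zero on $Z$.

Fix $i\le a$ and $j\le b$. Since $\deg_{a,b}Z>0$, the $a+b-2$ forms other than $\alpha_i$ and $\beta_j$ have a common zero $z_{ij}\in Z$. By the choice of the forms, neither $\alpha_i$ nor $\beta_j$ vanishes at $z_{ij}$. Thus $\alpha_{i'}\otimes\beta_{j'}$ is nonzero at $z_{ij}$ exactly when $(i',j')=(i,j)$.

The $ab$ forms $\alpha_i\otimes\beta_j$ are therefore linearly independent on $Z$. So the restriction of $A$ to $Z$ has dimension at least $ab$, and it is spanned by the restrictions of the elements of any basis. ∎

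## 3. The Koszul determinant

Let $\theta_1,\dots,\theta_k$ be a basis of $K^k$. Write $\Lambda^j=\Lambda^jK^k$ and identify $\Lambda^k$ with $K$. Let $\Theta_s$ be the matrix of the bilinear form
$$\Lambda^{m-1}\times\Lambda^{l-1}\to K,\qquad(\omega,\eta)\mapsto\theta_s\wedge\omega\wedge\eta .$$
Wedging with a nonzero vector has rank $\binom{k-1}{m-1}=D$ on $\Lambda^{m-1}$. Hence
$$\operatorname{rank}\Big(\sum_s\lambda_s\Theta_s\Big)\le D\qquad\text{for all }\lambda\in K^k.\tag{5}$$

View elements of $A$ as $l\times m$ matrices. For $X=(X_1,\dots,X_k)\in A^k$ define
$$\Phi(X)=\sum_{s=1}^k\Theta_s\otimes X_s .$$
This is a square matrix of size $l\binom{k}{m-1}=m\binom{k}{l-1}=kD$. It represents the Koszul flattening
$$\Lambda^{m-1}\otimes U\to\Lambda^m\otimes V^*,\qquad\omega\otimes u\mapsto\sum_s(\theta_s\wedge\omega)\otimes X_s(u,\cdot).$$

The next lemma is a classical type of determinantal formula for the hyperdeterminant of boundary format [GKZ, Chs. 13–14]. We include a proof that works in every characteristic. For $l=m$, the nonsingular tuple used in it also appears in [Lo, Lemma 3.1].

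**Lemma 3.** *$\det\Phi$ is a nonzero scalar multiple of $\mathrm{Ch}_\Sigma$.*

*Proof.* First we show $\det\Phi\ne0$. Choose $\alpha_1,\dots,\alpha_k\in U^*$ with any $l$ of them independent, and $\beta_1,\dots,\beta_k\in V^*$ with any $m$ of them independent. Put $X_s=\alpha_s\otimes\beta_s$.

Suppose that $\sum_{|I|=m-1}\theta_I\otimes u_I$ lies in the kernel, where $\theta_I=\bigwedge_{s\in I}\theta_s$. For each $m$-set $J$, the coefficient of $\theta_J$ in the image is
$$\sum_{s\in J}\pm\,\alpha_s(u_{J\setminus\{s\}})\,\beta_s=0 .$$
The $\beta_s$ with $s\in J$ are independent, so $\alpha_s(u_I)=0$ whenever $s\notin I$. For each $I$ there are $l$ such indices $s$, so $u_I=0$. Thus $\Phi(X)$ is nonsingular.

Next suppose that $X_1,\dots,X_k$ have a common zero $([u],[v])\in\Sigma$. Let $\xi_1,\dots,\xi_{m-1}$ be a basis of $v^\perp\subset V^*$. Each $X_s(u,\cdot)$ lies in $v^\perp$, so
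$$\sum_s\theta_s\otimes X_s(u,\cdot)=\sum_{j=1}^{m-1}y_j\otimes\xi_j\qquad\text{for some }y_j\in K^k.$$
Take an $(m-1)$-dimensional subspace of $K^k$ containing all the $y_j$, and let $\omega\neq0$ span its top exterior power. Then $y_j\wedge\omega=0$ for all $j$. So $\omega\otimes u$ lies in the kernel, and $\det\Phi(X)=0$.

By (C1) and the Nullstellensatz, $\mathrm{Ch}_\Sigma$ divides $\det\Phi$. Both polynomials have total degree $kD$. ∎

## 4. Few basis vectors support almost all of the Koszul rank

Fix an arbitrary basis $E_1,\dots,E_{lm}$ of $A$. For $P\subseteq\{1,\dots,lm\}$ put
$$\rho(P)=\frac1D\max\big\{\operatorname{rank}\Phi(X):\ X_1,\dots,X_k\in\operatorname{span}(E_p:p\in P)\big\}.$$
Thus $0\le\rho(P)\le k$.

**Theorem 4.**

1. *For every integer $t\ge0$ there is a set $P$ with $|P|\le t$ and $\rho(P)\ge k-\dfrac{k^2}{k+t}$.*
2. *For every real $w\ge1$ there is a set $P$ with $w\rho(P)-|P|\ge k(\sqrt w-1)^2$.*

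### 4.1 Cutting cycles

A *cycle* is a finite formal sum $\Gamma=\sum n_ZZ$ of subvarieties of $\Sigma$ with positive integer coefficients. Its components may have different dimensions, and the empty sum $0$ is allowed. For $E\in A$ define
$$E*Z=\begin{cases}Z&\text{if }E|_Z=0,\\ Z\cdot E&\text{if }E|_Z\ne0\text{ and }d(Z)\ge2,\\ 0&\text{if }E|_Z\ne0\text{ and }d(Z)=1.\end{cases}$$
Define also
$$\mu(Z)=d(Z)\deg Z,\qquad\psi(Z)=\sum_{a+b=d(Z)+1}\binom{a+b}{a}\deg_{a,b}Z .$$
Extend $E*{}$, $\mu$ and $\psi$ additively to cycles. We have
$$\mu(\Sigma)=kD,\qquad\psi(\Sigma)=\binom{l+m}{l}=\frac{k(k+1)}{lm}\,D.\tag{6}$$

Cutting a component of positive dimension lowers $d$ by one and preserves the total degree. Cutting a point deletes it. Therefore
$$\mu(\Gamma)-\mu(E*\Gamma)=\sum_{Z:\ E|_Z\ne0}n_Z\deg Z.\tag{7}$$

Successive cutting of this kind is familiar from the Stückrad–Vogel intersection algorithm [FOV] and from the study of initial terms of Chow forms [KSZ]. We show that $\mu$ bounds the corank of $\Phi$, and that $\psi$ forces $\mu$ to decrease quickly.

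### 4.2 The quantity $\mu$ bounds the corank

**Lemma 5.** *Let $p_1,\dots,p_t\in P$. Put $\Gamma_0=\Sigma$ and $\Gamma_i=E_{p_i}*\Gamma_{i-1}$. Then $\rho(P)\ge k-\mu(\Gamma_t)/D$.*

*Proof.* Write $X_s=\sum_px_{sp}E_p$. For a nonzero polynomial $Q$ in the $x_{sp}$, let $\deg_PQ$ be its total degree in the variables $x_{sp}$ with $p\in P$. This degree is additive on products. Define
$$\Delta(Z)=\mu(Z)-\deg_P\mathrm{Ch}_Z,$$
and extend $\Delta$ additively to cycles. Clearly $\Delta(\Gamma)\le\mu(\Gamma)$. We claim that
$$\Delta(Z)\le\Delta(E_p*Z)\qquad\text{for }p\in P.\tag{8}$$

This is trivial if $E_p|_Z=0$. If $Z$ is a point at which $E_p$ is nonzero, then $\deg_P\mathrm{Ch}_Z=1$ and both sides are $0$.

In the remaining case let $d=d(Z)$ and $Z\cdot E_p=\sum e_YY$. Set $x_{1q}=0$ for all $q\ne p$, so that $X_1=x_{1p}E_p$. By (C1) and (C2), $\mathrm{Ch}_Z$ becomes the nonzero polynomial
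$$c\,x_{1p}^{\deg Z}\prod_Y\mathrm{Ch}_Y(X_2,\dots,X_d)^{e_Y}.$$
Setting variables to zero cannot raise $\deg_P$. Hence
$$\deg_P\mathrm{Ch}_Z\ge\deg Z+\sum_Ye_Y\deg_P\mathrm{Ch}_Y .$$
Subtracting this from $\mu(Z)=\deg Z+\sum e_Y\mu(Y)$ gives (8).

By (8), $\Delta(\Sigma)\le\Delta(\Gamma_t)\le\mu(\Gamma_t)$. Lemma 3 now gives
$$\deg_P\det\Phi\ge kD-\mu(\Gamma_t).$$

Finally write $\Phi=\Phi'+\Phi''$, where $\Phi'$ collects the terms with $p\in P$ and $\Phi''$ the others. Since $K$ is infinite, every minor of $\Phi'$ of size greater than $D\rho(P)$ is the zero polynomial. The determinant of $\Phi'+\Phi''$ is a signed sum of products of a minor of $\Phi'$ and the complementary minor of $\Phi''$. Hence $\deg_P\det\Phi\le D\rho(P)$, and the lemma follows. ∎

### 4.3 Some basis vector makes a large cut

**Lemma 6.** *$\psi(E*\Gamma)\le\psi(\Gamma)$ for every cycle $\Gamma$ and every $E\in A$.*

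*Proof.* It suffices to treat one subvariety $Z$ with $E|_Z\ne0$ and $d=d(Z)\ge2$. By (4),
$$\psi(Z\cdot E)=\sum_{a+b=d}\binom da\big(\deg_{a+1,b}Z+\deg_{a,b+1}Z\big).$$
For $a+b=d+1$, the coefficient of $\deg_{a,b}Z$ on the right is at most $\binom d{a-1}+\binom da=\binom{d+1}a$. This is its coefficient in $\psi(Z)$, and all bidegrees are nonnegative. ∎

**Lemma 7.** *If $\psi(\Gamma)\le\psi(\Sigma)$, then there is an index $p$ with*
$$\mu(E_p*\Gamma)\le\mu(\Gamma)-\frac{\mu(\Gamma)^2}{k^2D}.$$

*Proof.* Let $\Gamma=\sum n_ZZ$. Consider all triples $(Z,a,b)$ in which $Z$ is a component of $\Gamma$ and $a+b=d+1$, where $d=d(Z)$. Give each triple the weight
$$\nu=n_Z\binom{d-1}{a-1}\deg_{a,b}Z\ \ge0 .$$
Sums involving $\nu$ run over all these triples. By (3), the weights belonging to $Z$ add up to $n_Z\deg Z$. So
$$\mu(\Gamma)=\sum\nu\,d .$$

Let $\sigma(Z)$ be the number of indices $p$ with $E_p|_Z\ne0$. By Lemma 2, $\sigma(Z)\ge ab$ whenever $\nu>0$. Summing (7) over the basis gives
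$$S:=\sum_{p=1}^{lm}\big(\mu(\Gamma)-\mu(E_p*\Gamma)\big)=\sum\nu\,\sigma(Z)\ \ge\ \sum\nu\,ab .$$

We have $\binom{d-1}{a-1}\frac{d(d+1)}{ab}=\binom{a+b}a$ and $\frac d{d+1}\le\frac k{k+1}$. With (6), these give
$$\sum\nu\,\frac{d^2}{ab}\ \le\ \frac k{k+1}\sum\nu\,\frac{d(d+1)}{ab}\ =\ \frac k{k+1}\,\psi(\Gamma)\ \le\ \frac{k^2D}{lm}.$$

By the Cauchy–Schwarz inequality,
$$\mu(\Gamma)^2\le\Big(\sum\nu\,ab\Big)\Big(\sum\nu\,\frac{d^2}{ab}\Big)\le\frac S{lm}\,k^2D .$$
At least one of the $lm$ terms of $S$ is at least $S/(lm)$. ∎

### 4.4 Proof of Theorem 4

Start with $\Gamma_0=\Sigma$. Given $\Gamma_t$, choose $p_{t+1}$ by Lemma 7 and put $\Gamma_{t+1}=E_{p_{t+1}}*\Gamma_t$. By Lemma 6, the hypothesis of Lemma 7 holds at every step.

Put $P_t=\{p_1,\dots,p_t\}$ and $\delta_t=\mu(\Gamma_t)/D\ge0$. By (6) and Lemmas 5 and 7,
$$|P_t|\le t,\qquad\rho(P_t)\ge k-\delta_t,\qquad\delta_0=k,\qquad\delta_{t+1}\le\delta_t-\frac{\delta_t^2}{k^2}.$$

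Suppose that $\delta_t\le k^2/(k+t)$, as is true for $t=0$. For $0\le\varepsilon\le1$ we then have
$$(1-\varepsilon)\delta_t+\varepsilon\delta_{t+1}\ \le\ \delta_t\Big(1-\frac{\varepsilon\delta_t}{k^2}\Big)\ \le\ \frac{\delta_t}{1+\varepsilon\delta_t/k^2}\ \le\ \frac{k^2}{k+t+\varepsilon}.\tag{9}$$
The last step uses that $x\mapsto x/(1+\varepsilon x/k^2)$ is increasing for $x\ge0$. Taking $\varepsilon=1$ shows by induction that $\delta_t\le k^2/(k+t)$ for all $t$. This proves part 1, and it shows that (9) holds for all $t$.

For part 2, write $k(\sqrt w-1)=t+\varepsilon$ with $t\ge0$ an integer and $0\le\varepsilon<1$. By (9),
$$(1-\varepsilon)(t+w\delta_t)+\varepsilon(t+1+w\delta_{t+1})\le k(\sqrt w-1)+\frac{wk^2}{k\sqrt w}=k(2\sqrt w-1).$$
So some $j\in\{t,t+1\}$ satisfies $j+w\delta_j\le k(2\sqrt w-1)$. For this $j$,
$$w\rho(P_j)-|P_j|\ge wk-(j+w\delta_j)\ge k(\sqrt w-1)^2 .\qquad∎$$

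## 5. Proof of Theorem 1

An identity (1) over $F$ remains valid over the algebraic closure $K$ of $F$, so we work over $K$. Identify $l\times m$ matrices with $U\otimes V$. If $u_1,\dots,u_w$ are the columns of $G$ and $v_1,\dots,v_w$ are the rows of $H$, then $GH=\sum_ju_j\otimes v_j$. Applying a form $E\in A$ to (1) gives
$$\sum_{j=1}^wE(u_j,v_j)=\sum_{i=1}^rE(C_i)\,f_i\,g_i .\tag{10}$$

Every matrix of rank one is a product $GH$, so the $C_i$ span $U\otimes V$. Renumber them so that $C_1,\dots,C_{lm}$ is a basis, and let $E_1,\dots,E_{lm}$ be the dual basis of $A$. By part 2 of Theorem 4, there is a set $P$ with
$$w\rho(P)-|P|\ge k(\sqrt w-1)^2.\tag{11}$$

Choose $X_1,\dots,X_k\in\operatorname{span}(E_p:p\in P)$ with $\operatorname{rank}\Phi(X)=D\rho(P)$. Put
$$B_i=\sum_{s=1}^kX_s(C_i)\,\Theta_s\qquad(1\le i\le r).$$
Each $B_i$ has rank at most $D$ by (5). If $i\le lm$ and $i\notin P$, then $X_s(C_i)=0$ for all $s$, so $B_i=0$. Therefore
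$$\sum_{i=1}^r\operatorname{rank}B_i\le D\,(r-lm+|P|).\tag{12}$$

**Rank.** Suppose that each $f_i$ depends only on $G$ and each $g_i$ only on $H$. Identify these forms with their coefficient vectors. Comparing coefficients in (10) gives
$$E\otimes I_w=\sum_iE(C_i)\,f_ig_i^{\mathsf T}.$$
Take $E=X_s$, tensor with $\Theta_s$, and sum over $s$:
$$\Phi(X)\otimes I_w=\sum_iB_i\otimes f_ig_i^{\mathsf T}.$$
The left side has rank $wD\rho(P)$. By (12), the right side has rank at most $D(r-lm+|P|)$. Together with (11), this gives
$$r\ \ge\ lm+w\rho(P)-|P|\ \ge\ lm+k(\sqrt w-1)^2 .\tag{13}$$

**Multiplicative complexity.** Now let $l=m$, and let $f_i,g_i$ be arbitrary linear forms in the entries of $G$ and $H$. Take the matrix of formal second partial derivatives on both sides of (10). In every characteristic this gives
$$\begin{pmatrix}0&E\otimes I_w\\E^{\mathsf T}\otimes I_w&0\end{pmatrix}=\sum_iE(C_i)\,N_i,\qquad N_i=f_ig_i^{\mathsf T}+g_if_i^{\mathsf T}.$$
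Each $N_i$ has rank at most $2$.

Again take $E=X_s$, tensor with $\Theta_s$, and sum over $s$. The right side becomes $\sum_iB_i\otimes N_i$, which has rank at most $2D(r-lm+|P|)$ by (12). After permuting rows and columns, the left side becomes block antidiagonal, with blocks
$$\Phi(X)\otimes I_w\qquad\text{and}\qquad\Big(\sum_s\Theta_s\otimes X_s^{\mathsf T}\Big)\otimes I_w .$$

Since $l=m$, we have $\Theta_s^{\mathsf T}=(-1)^{m-1}\Theta_s$ for every $s$. Hence $\sum_s\Theta_s\otimes X_s^{\mathsf T}=\pm\Phi(X)^{\mathsf T}$, and the left side has rank $2wD\rho(P)$. So (13) holds again.

Finally, for $l=m=w=n$,
$$n^2+(2n-1)(\sqrt n-1)^2=3n^2-4n^{3/2}+n+2\sqrt n-1 .\qquad∎$$

## 6. Numerical comparison

For square matrices, Theorem 1 exceeds all the bounds of [B1], [L] and [MR2] as soon as $n\ge90$. It suffices to check this for the smaller quantity $3n^2-4n^{3/2}+n$.

* For $p\ge3$, both versions of (2) have $c_p\ge4(p+1)$. So $\frac{n^2}{p+1}+c_pn\ge4n^{3/2}$ for every $n$, by the inequality of arithmetic and geometric means.
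* The excess over $\frac{11}4n^2-17n$ is $\frac n4(n-16\sqrt n+72)$, which is always positive.
* The excess over $\frac83n^2-7n$ is $\frac n3(n-12\sqrt n+24)$, which is positive for $n\ge90$. In that range, $\frac83n^2-7n$ is at least Bläser's bound and at least the bounds (2) with $p\le2$.
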